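# The sharp threshold for vanishing geodesic distance on Hamiltonian, contact and volume-preserving diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauer, Harms and Preston proved that the right-invariant $H^{-1/2}$ metric on area-preserving diffeomorphisms has degenerate geodesic distance. They conjectured that this is sharp and left the range $-1/2<\sigma<0$ open. We prove that the $H^\sigma$ distance on a surface is non-degenerate exactly when $\sigma>-1/2$, whereas in higher dimensions it is degenerate for every $\sigma<0$. More generally, we settle the question for all $W^{s,p}$ norms on the Hamiltonian, contact and exact volume-preserving groups. In the Hamiltonian and contact cases, the same threshold decides whether a uniform limit of flows has a unique generator.

## 1. Introduction

### 1.1 Results

Let $M$ be a closed connected manifold. We consider three kinds of vector fields $X$. Each is described by a *potential* and comes with a number $m$.

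| Case | Structure | Potential of $X$ | $m$ |
|---|---|---|---|
| Ham | symplectic form $\omega$, $\dim M=2n$ | a function $H$ with $\iota_X\omega=dH$ | $n$ |
| Cont | contact form $\alpha$, $\dim M=2n+1\ge3$ | $H=\alpha(X)$, for $X$ a contact field | $n+1$ |
| Vol | volume form $\mu$, $\dim M=d\ge3$ | a $(d-2)$-form $H$ with $\iota_X\mu=dH$ | $\infty$ |

Write $\varphi_H^t$ for the flow of a time-dependent potential $H$, and $\mathcal G$ for the group of time-one maps. We allow piecewise smooth time dependence, which can always be smoothed by reparametrization. For $s\ge0$ and $1\le p<\infty$ put
$$\ell(\varphi)=\inf\Big\{\int_0^1\|H_t\|_{W^{s,p}}\,dt:\ \varphi_H^1=\varphi\Big\}.$$
The right-invariant geodesic distance between $\varphi$ and $\psi$ is $\ell(\varphi\psi^{-1})$.

**Theorem 1.** *If $s\ge1$ or $sp>m$, the geodesic distance on $\mathcal G$ is non-degenerate. If $s<1$ and $sp\le m$, it vanishes identically.*

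Thus the symplectic threshold is half of the Sobolev embedding threshold. Positivity persists for norms that bound neither the Hamiltonian in $L^\infty$ nor its vector field in $L^1$.

In hydrodynamics one measures the vector field, whose order is $\sigma=s-1$. On a surface, the geodesic equation of the $H^\sigma$ metric is the Euler equation for $\sigma=0$ and the surface quasi-geostrophic (SQG) equation for $\sigma=-1/2$. The generalized SQG equations lie in between.

**Theorem 2.** *Let $M$ be a Riemannian manifold of bounded geometry, not necessarily compact, with a symplectic form or a volume form. Consider the group generated by compactly supported isotopies preserving that form, with the right-invariant $H^\sigma$ metric on vector fields.*

1. *If $\dim M=2$, the geodesic distance is non-degenerate if and only if $\sigma>-1/2$.*
2. *If $\dim M\ge3$, it is non-degenerate if and only if $\sigma\ge0$.*

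*The same holds if only isotopies with compactly supported potentials are allowed.*

Return to closed $M$, in case Ham or Cont. Let $E$ be $W^{s,p}(M)$ or $C^0(M)$, taken modulo constants in case Ham. We say that $H\in L^1([0,1];E)$ *generates* a path of homeomorphisms $\Phi_t$ if there are smooth $H^j\to H$ in $L^1([0,1];E)$ such that $\varphi^t_{H^j}\to\Phi_t$ uniformly on $[0,1]\times M$.

**Theorem 3.**

1. *If $E=C^0$, or $E=W^{s,p}$ with $s\ge1$ or $sp>m$, a path has at most one generator.*
2. *If $E=W^{s,p}$ with $s<1$ and $sp\le m$, every smooth function on $M$ generates the constant path at the identity.*

### 1.2 Previous results

For the full diffeomorphism group in dimension $d$, with the norm placed on vector fields, the problem is solved. Following Michor–Mumford [MM] and Bauer–Bruveris–Harms–Michor [BBHM], Jerrard and Maor [JM1, JM2] showed that the distance vanishes exactly when $s<1$ and $sp\le d$. For our three groups, the best results I know are these.

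* **Ham.** The distance vanishes for $s=0$ (Eliashberg–Polterovich [EP]) and for $p=2$, $s\le1/2$ (Bauer–Harms–Preston [BHP]). Positivity for $s\ge1$ is classical [ER]. Positivity for $sp>2n$ follows from the non-degeneracy of Hofer's metric [H, LM]. The authors of [BHP] conjecture that their results are sharp and list $-1/2<\sigma<0$ on surfaces as open. Theorem 2 shows that their exponent is sharp on surfaces and is not sharp in any higher dimension.
* **Cont.** Shelukhin [Sh] proved non-degeneracy for the $L^\infty$ norm, hence for $sp>2n+1$. He also observed degeneracy for $s=0$.
* **Vol.** Positivity for $s\ge1$ is classical, and [BHP] singles out $\sigma=0$ as critical in dimension three. This is the easy case, included to complete the classification.

Theorem 3(1) for Ham and $E=C^0$ is the theorem of Buhovsky and Seyfaddini [BS], which improved Viterbo's [V]. For Cont and $E=C^0$, Müller and Spaeth [MS] proved uniqueness assuming also that the conformal factors converge uniformly. Theorem 3 removes that assumption and gives the sharp Sobolev range in both cases.

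### 1.3 Method

The idea of [BS] is to exploit conjugation invariance until only the smooth energy–capacity inequality is needed. Conjugation by a locally supported map $k$ replaces $H$ by the localized function $H\circ k-H$. Averaging over translations then removes the roughness of $H$.

Section 3, on geodesic distance, has two steps that resemble these. We choose $k$ supported near a finite union of Lagrangian cubes. Averaging over translations then requires the Sobolev embedding in only $n$ variables. Section 6 uses the full scheme of [BS]: the null Hamiltonians form a closed invariant linear space, and such a space, if nonzero, contains a nonzero smooth function.

Section 4 shows that Lagrangian sets are the only obstruction. A short path displaces all of an open set except a neighbourhood of finitely many Lagrangian planes.

Other borrowed ideas are as follows. The commutator trick comes from [EP]. Usher [U] observed that Hofer-type bounds can be expressed through the restriction of the Hamiltonian to a fixed subset. Lagrangian skeleta with symplectically small complement go back to Biran [Bi].

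## 2. Preliminaries

For $0<s<1$, the Sobolev–Slobodeckij norm on $\mathbb R^k$ is given by
$$\|u\|_{s,p}^p=\|u\|_{L^p}^p+\iint\frac{|u(x)-u(y)|^p}{|x-y|^{k+sp}}\,dx\,dy .$$
We use the following standard facts; see [T].

**(S1)** On functions with support in a fixed compact set, multiplication by a smooth function and pull-back by a diffeomorphism are bounded on $W^{s,p}$. The bounds are locally uniform in the $C^\infty$ topology.

**(S2)** If $s<1$ and $u$ has support in a fixed compact set, then $\|u\|_{s,p}\le C\|u\|_\infty^{1-s}\|u\|_{C^1}^s$.

**(S3)** If $s<1$ and $F\in C_c^\infty(\mathbb R^l\times\mathbb R^k)$, then $\|F(x,y)\eta(y)\|_{s,p}\le C_F\|\eta\|_{W^{s,p}(\mathbb R^k)}$.

**(S4)** If $s<1$ and $sp>n$, then for $u\in C_c^\infty(\mathbb R^n\times\mathbb R^n)$,
$$\int\sup_x|u(x,y)|^p\,dy\le C\int\|u(\cdot,y)\|^p_{W^{s,p}(\mathbb R^n)}\,dy\le C'\|u\|^p_{s,p}.$$
These are the Sobolev embedding and the Fubini property [T, §2.5.13].

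**(S5)** If $s<1$ and $sp\le k$, there are $\eta\in C_c^\infty(\mathbb R^k;[0,1])$, equal to $1$ near $0$, with arbitrarily small support and arbitrarily small $W^{s,p}$ norm.

To see (S5), fix one bump function $\eta$ and consider $\eta(2^j\cdot)$. Its $L^p$ norm tends to $0$, and its seminorm is proportional to $2^{j(s-k/p)}$. This settles $sp<k$. If $sp=k$, then $p>1$ and the sequence tends weakly to $0$. By Mazur's lemma, convex combinations of its tails tend to $0$ in norm.

For $\psi\in\mathcal G$, the flow $\psi^{-1}\varphi_H^t\psi$ has a potential that we denote by $\psi^*H$. This is the usual pull-back in cases Ham and Vol. In case Cont it is $e^{-g}H\circ\psi$, where $\psi^*\alpha=e^g\alpha$. Let $C_\psi$ be the operator norm of $\psi^*$, which is finite by (S1). Concatenation, time reversal and conjugation of paths give
$$\ell(\varphi\psi)\le\ell(\varphi)+\ell(\psi),\qquad \ell(\varphi^{-1})=\ell(\varphi),\qquad \ell(\psi^{-1}\varphi\psi)\le C_\psi\ell(\varphi).\tag{1}$$
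In particular, $\{\ell=0\}$ is a normal subgroup. If $K$ is autonomous, the path $\varphi_K^{-t}\varphi_H^t$ has potential $(\varphi_K^t)^*(H_t-K)$. Hence
$$\ell(\varphi_K^{-\tau}\varphi_H^\tau)\le\int_0^\tau C_{\varphi_K^t}\,\|H_t-K\|\,dt.\tag{2}$$

For a relatively compact open set $\Omega$, define $\mathcal G(\Omega)$ and $\ell_\Omega\ge\ell$ using only potentials compactly supported in $\Omega$. They also satisfy (1) and (2).

We need two deep results.

* **Non-degeneracy of Hofer's metric** (Lalonde–McDuff [LM]). On every symplectic manifold, compact or not, the length $\int(\max H_t-\min H_t)\,dt$ induces a non-degenerate bi-invariant metric $d_H$ on the group $\mathrm{Ham}_c$ of compactly supported Hamiltonian diffeomorphisms.
* **Simplicity.** For closed connected $M$, the group $\mathcal G$ is simple. This is due to Banyaga [B1] for Ham, Thurston for Vol (see [B2, Chapter 5]), and Rybicki [R] for Cont. If $\Omega$ is a Darboux ball, then $\mathcal G(\Omega)$ is simple in case Cont [R]. In case Ham, the kernel of the Calabi homomorphism $\varphi_H^1\mapsto\int_0^1\int_\Omega H_t\,\omega^n dt$ is simple [B1].

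## 3. Positivity

Let $(M^{2n},\omega)$ be any symplectic manifold. We assume no tameness at infinity, because we will apply the results to symplectizations.

Let $\Omega\subset M$ be a Darboux ball centred at $0$, with coordinates $z_i=(x_i,y_i)\in\mathbb R^2$. Fix $a>0$ and $\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi=1$ on $[-5a,5a]^{2n}$. Put $P=[-a,a]^2$ and $Q=P^n$. Define
$$\Gamma_r=(r\mathbb Z\times\mathbb R)\cup(\mathbb R\times r\mathbb Z),\qquad A_r=(\Gamma_r\cap P)^n.$$
The compact set $A_r$ lies in a finite union of affine coordinate $n$-planes.

**Lemma 4.** *There are $r,c>0$ and $f\in\mathrm{Ham}_c(\operatorname{int}Q)$ with the following property. For every open neighbourhood $\mathcal O$ of $A_r$, there is $k\in\mathrm{Ham}_c(\mathcal O)$ with $d_H(fk,kf)\ge c$. Here $d_H$ is the Hofer metric of $M$.*

*Proof.* Choose $G_0\in C_c^\infty(\operatorname{int}P)$ such that $G=\prod_iG_0(z_i)$ has $\varphi_G^1\ne\mathrm{id}$. This map displaces a small ball in $\operatorname{int}Q$. Choose $f\neq\mathrm{id}$ generated in that ball. Then $f$ does not commute with $\varphi_G^1$.

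Put $\nu(g)=d_H(fg,gf)$. By bi-invariance,
$$\nu(gg')\le\nu(g)+\nu(g'),\qquad|\nu(g)-\nu(g')|\le2d_H(g,g').\tag{3}$$
By [LM], $c:=\frac12\nu(\varphi_G^1)$ is positive.

*Step 1: a commuting decomposition.* Let $r$ be small and $0<w<r/10$. Constants below are independent of $r$ and $w$.

For each open square $D$ of $\mathbb R^2\setminus\Gamma_r$, let $\gamma_D$ be the value of $G_0$ at its centre. Put $D_w=\{z\in D:\operatorname{dist}(z,\Gamma_r)>w\}$. Let $S$ be the mollification of $\sum_D\gamma_D1_D$ by a non-negative kernel supported in the disc of radius $w$. Then
$$S=\gamma_D\ \text{ on }D_w,\qquad\|S-G_0\|_\infty\le Cr.$$
Choose $b_D\in C_c^\infty(D_w)$ equal to $1$ on $D_{2w}$, and put
$$B=\sum_D\gamma_Db_D,\qquad K=S-B.$$
The functions $S,B,K$ are supported in $\operatorname{int}P$, and $K$ is supported within distance $2w$ of $\Gamma_r$. They Poisson commute, because $dS=0$ on $\operatorname{supp}B$.

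Define
$$\hat S=\prod_iS(z_i),\qquad\hat K=\prod_iK(z_i),\qquad R_i=\Big(\prod_{j<i}K(z_j)\Big)B(z_i)\Big(\prod_{j>i}S(z_j)\Big).$$
These functions also Poisson commute, and $\hat S=\hat K+\sum_iR_i$ by telescoping. Therefore
$$\varphi^1_{\hat S}=\varphi^1_{\hat K}\varphi^1_{R_1}\cdots\varphi^1_{R_n},\qquad d_H(\varphi^1_{\hat S},\varphi_G^1)\le Cr.\tag{4}$$

*Step 2: each $\varphi^1_{R_i}$ almost commutes with $f$.* Choose a smooth $r$-periodic sawtooth function $h$ with $|h|\le3ar$, such that $h'(y)=3a$ whenever $\operatorname{dist}(y,r\mathbb Z)\ge w$. Let $\psi$ be the time-one map of $\chi\,h(y_i)$. Its Hofer norm is at most $6ar$.

On $\operatorname{supp}R_i$ we have $\operatorname{dist}(y_i,r\mathbb Z)\ge w$. So $\psi$ translates this set by $3a$ along the $x_i$-axis, which moves it off $Q$. Hence $\psi\varphi^1_{R_i}\psi^{-1}$ commutes with $f$, and (3) gives
$$\nu(\varphi^1_{R_i})\le2d_H(\varphi^1_{R_i},\psi\varphi^1_{R_i}\psi^{-1})\le24ar.$$

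*Step 3.* By (3) and (4), $\nu(\varphi^1_{\hat K})\ge2c-C'r$. Fix a small $r$ with $C'r\le c$. Given $\mathcal O$, take $w$ so small that $\operatorname{supp}\hat K\subset\mathcal O$, and put $k=\varphi^1_{\hat K}$. ∎

Fix this $r$ and write $A=A_r$.

**Proposition 5.** *Let $\varphi_t$ be a symplectic isotopy of $M$, not necessarily compactly supported, with $\varphi_0=\mathrm{id}$ and $\varphi_1(\Omega)\cap\Omega=\emptyset$. Let $H_t$ be a Hamiltonian on $\Omega$ for its vector field $X_t$. Then*
$$\int_0^1\max_{A+v}|H_t|\,dt\ge c/8\qquad\text{for every } v\in\mathbb R^{2n} \text{ with } |v|<a.\tag{5}$$
*If $s<1$ and $sp>n$, then $\int_0^1\|\chi H_t\|_{s,p}\,dt\ge c'$, where $c'>0$ is independent of the isotopy.*

*Proof.* First let $v=0$. Take $\mathcal O\Subset\Omega$ and $k$ as in Lemma 4. The path $k_t=\varphi_t^{-1}k\varphi_t$ has vector field
$$(\varphi_t^{-1})_*(k_*X_t-X_t).$$
The function $H_t\circ k^{-1}-H_t$ is supported in $\operatorname{supp}k$. Extended by zero, it is a Hamiltonian on all of $M$ for $k_*X_t-X_t$. Thus $k_t$ has the compactly supported Hamiltonian $(H_t\circ k^{-1}-H_t)\circ\varphi_t$. Since $k$ preserves $\mathcal O$,
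$$d_H(k,k_1)\le4\int_0^1\sup_{\mathcal O}|H_t|\,dt.$$
The map $k_1$ is supported in $\varphi_1^{-1}(\Omega)$, which is disjoint from $\Omega$. Hence $\nu(k_1)=0$, and (3) gives
$$c\le\nu(k)\le8\int_0^1\sup_{\mathcal O}|H_t|\,dt.$$
Shrinking $\mathcal O$ to $A$ proves (5) for $v=0$.

For general $v$, conjugate $f$ and $k$ by an element of $\mathrm{Ham}_c(\Omega)$ that equals translation by $v$ near $Q$. This preserves $d_H(fk,kf)$, so the same argument applies.

Finally, $A$ lies in finitely many affine coordinate $n$-planes $\Pi_j$, and $\chi=1$ on $A+v$. By Hölder's inequality and (S4),
$$\int_{|v|<a}\max_{A+v}|H_t|\,dv\le\sum_j\int_{|v|<a}\sup_{\Pi_j+v}|\chi H_t|\,dv\le C\|\chi H_t\|_{s,p}.$$
Integrating (5) over $v$ proves the last assertion. ∎

We return to the three groups of §1.1.

**Corollary 6.** *Suppose $s\ge1$ or $sp>m$. For each nonempty open $V\subset M$ there is $e(V)>0$ such that $\ell(\varphi)\ge e(V)$ whenever $\varphi(V)\cap V=\emptyset$. In cases Ham and Cont this also holds for the $C^0$ norm.*

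*Proof.* Suppose a volume-preserving isotopy $\varphi_t$ displaces $V$ at time one. For a fixed nonzero $\beta\in C_c^\infty(V)$,
$$2\|\beta\|_{L^1}=\|\beta\circ\varphi_1-\beta\|_{L^1}\le\int_0^1\|d\beta(X_t)\|_{L^1}\,dt.\tag{6}$$
This handles $s\ge1$ in cases Ham and Vol. Proposition 5, with $\Omega\subset V$, handles the rest of case Ham.

In case Cont, lift the isotopy to the symplectization $(\mathbb R\times M,d(e^\theta\alpha))$, which has dimension $2(n+1)$. Up to sign, the lift has Hamiltonian $e^\theta H_t$. It displaces any fixed Darboux ball $\Omega\Subset\mathbb R\times V$. Apply (6) on $\Omega$ if $s\ge1$, and apply (5) for the $C^0$ norm. If $s<1$ and $sp>n+1$, apply Proposition 5 together with the bound $\|\chi e^\theta H_t\|_{s,p}\le C\|H_t\|_{s,p}$, which follows from (S1) and (S3). ∎

## 4. Vanishing

**Proposition 7.** *Suppose $s<1$ and $sp\le m$. For every small coordinate ball $\Omega$, the function $\ell_\Omega$ vanishes on some nontrivial commutator in $\mathcal G(\Omega)$.*

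The usual criterion for degeneracy [EP, Sh, BHP] asks for short paths that displace an open set. The next lemma allows us to leave behind a set of small capacity.

**Lemma 8.** *Let $U\subset\Omega$ be nonempty and open. Suppose that for each autonomous potential $F$ compactly supported in $U$, there are such potentials $F_j$ and maps $\psi_j\in\mathcal G(\Omega)$ with*
$$\|F_j-F\|_{s,p}\to0,\qquad\ell_\Omega(\psi_j)\to0,\qquad\psi_j(\operatorname{supp}F_j)\cap U=\emptyset.$$
*Then $\ell_\Omega$ vanishes on a nontrivial commutator.*

*Proof.* Choose $F$ with $f=\varphi_F^1\ne\mathrm{id}$. As in Lemma 4, choose $g\in\mathcal G(U)$ not commuting with $f$. Put $f_j=\varphi^1_{F_j}$. By (1) and (2), $\ell_\Omega(f_j^{-1}f)\to0$.

The map $\tilde f_j=\psi_jf_j\psi_j^{-1}$ is supported outside $U$, so it commutes with $g$. Put
$$e_j=f\tilde f_j^{-1}=f\,(\psi_j\,f_j^{-1}f)\,f^{-1}\,\psi_j^{-1}.$$
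By (1), $\ell_\Omega(e_j)\to0$. Since $f=e_j\tilde f_j$, we have $fgf^{-1}g^{-1}=e_jge_j^{-1}g^{-1}$. Therefore
$$\ell_\Omega(fgf^{-1}g^{-1})\le(1+C_{g^{-1}})\ell_\Omega(e_j)\to0.\qquad∎$$

### 4.1 Proof of Proposition 7 in case Ham

**Lemma 9.** *There is $L=L(n)$ such that for each $0<w<1/4$ there is $u_w\in C^\infty(\mathbb R^n)$ with*
$$|u_w|\le L,\qquad|\nabla u_w|\le L,\qquad|\nabla u_w(y)|\ge1\ \text{ if }\operatorname{dist}(y,\mathbb Z^n)\ge w.$$

*Proof.* The periodic function $\lambda(y)=\sum_i\cos\pi y_i$ has critical set $\mathbb Z^n$, and its critical points are non-degenerate. We turn them into conical points.

Let $\vartheta$ be an increasing homeomorphism of $[0,1/4]$, smooth with positive derivative away from $0$, such that $\vartheta(t)=\sqrt t$ near $0$ and $\vartheta(t)=t$ near $1/4$. For $q\in\mathbb Z^n$, $|e|=1$ and $0\le t\le1/4$, put $\Theta(q+te)=q+\vartheta(t)e$. Let $\Theta$ be the identity elsewhere.

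The function $u=\lambda\circ\Theta$ is continuous and periodic. Off $\mathbb Z^n$ it is smooth and has no critical points. At small distance $t$ from $\mathbb Z^n$, the vector $(\nabla\lambda)\circ\Theta$ has length comparable to $t^{1/2}$, and all singular values of $D\Theta$ are comparable to $t^{-1/2}$. After multiplying $u$ by a constant, we therefore have $1\le|\nabla u|\le C$ off $\mathbb Z^n$.

Fix a smooth $\beta:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. On each ball $|y-q|<w$, replace $u$ by
$$u(q)+\beta(|y-q|/w)\,(u(y)-u(q)).$$
Since $|u(y)-u(q)|\le Cw$ there, the resulting smooth function satisfies bounds independent of $w$. ∎

Use Darboux coordinates $(x,y)\in\mathbb R^n\times\mathbb R^n$. For small $a$, put $U=\{|x|<a,\ |y|<a\}$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\{|x|\le(1+2L)a,\ |y|\le a\}$. For $0<r<a$, let $\psi_{r,w}$ be the time-one map of
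$$2ar\,\chi(x,y)\,u_w(y/r).$$
This Hamiltonian has supremum $O(r)$ and $C^1$ norm $O(1)$. By (S2),
$$\ell_\Omega(\psi_{r,w})\le Cr^{1-s}\quad\text{uniformly in }w.\tag{7}$$
On $U$ the map is the shear $(x,y)\mapsto(x+2a\nabla u_w(y/r),y)$. It therefore sends
$$\{(x,y)\in U:\operatorname{dist}(y,r\mathbb Z^n)\ge rw\}\tag{8}$$
to a set disjoint from $U$.

Fix $r$. Since $sp\le n$, we can sum finitely many disjointly supported bumps from (S5) to obtain $\eta_r\in C_c^\infty(\mathbb R^n)$ with $\|\eta_r\|_{s,p}\le r$, equal to $1$ near each point of $r\mathbb Z^n\cap\{|y|\le2a\}$.

Given $F\in C_c^\infty(U)$, put $F_r=(1-\eta_r(y))F$. By (S3), $\|F_r-F\|_{s,p}\le C_Fr$. Now choose $w=w(r)$ so small that $\operatorname{supp}F_r$ lies in (8). By (7), Lemma 8 applies as $r\to0$. ∎

### 4.2 Proof of Proposition 7 in case Vol

Choose coordinates with $\mu=dx_1\wedge\dots\wedge dx_d$. Let $U=\{|x|<a\}$, and let $\chi\in C_c^\infty(\Omega)$ equal $1$ on $\{|x|\le4a\}$. The potential
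$$-2ar\,\chi\,\big(\sin(x_1/r)\,dx_3+\cos(x_1/r)\,dx_2\big)\wedge dx_4\wedge\dots\wedge dx_d$$
has norm $O(r^{1-s})$ by (S2). On $\{|x|<4a\}$ its vector field is
$$2a\big(\cos(x_1/r)\,\partial_2+\sin(x_1/r)\,\partial_3\big).$$
The time-one map moves each point of $U$ by exactly $2a$, so it displaces $U$. Apply Lemma 8 with $F_j=F$. ∎

### 4.3 Proof of Proposition 7 in case Cont

We use the construction of Jerrard and Maor [JM2]. We include a version of their proof because we need control of the supports.

**Lemma 10.** *Let $2\le m<\infty$, $s<1$ and $sp\le m$. Every ball in $\mathbb R^m$ contains a nonempty open set $U_0$ that is displaced by flows of vector fields $u_t$ supported in that ball, with $\int\|u_t\|_{s,p}\,dt$ arbitrarily small.*

*Proof.* After a fixed affine change of variables, the ball is centred at $0$ and has radius $5$. Write points as $(x,y)\in\mathbb R\times\mathbb R^{m-1}$, and put $U_0=\{|x|<1,\ |y|<1\}$.

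For small $r$, cover $\{|y|\le1\}$ by closed $r$-balls centred at a maximal $r$-separated subset. Split the balls into a number of families bounded in terms of $m$, so that in each family the doubled balls are disjoint. Consider one family, with centres $q$.

By (S5), choose $\eta$ supported in the $r$-ball of $\mathbb R^m$ and equal to $1$ on some $\delta$-ball, such that the field
$$\sum_q\eta(x-t,y-q)\,\partial_x$$
has norm at most $r$. Let $T$ be its flow from $t=-1$ to $t=1$. This map preserves $y$, does not decrease $x$, and is the identity for $|x|\ge2$. If $|y-q|<\delta$, then $x(t)=t$ is a trajectory. On those lines $T$ therefore maps $\{x>-1\}$ into $\{x>1\}$.

Choose $\kappa\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and $\zeta\in C_c^\infty(\{|y|<2\})$ equal to $1$ on $\{|y|\le1\}$. For $j=0,\dots,J$ in succession, flow for time $\log2$ along
$$-\kappa(x)\sum_q\zeta\big(2^j(y-q)/r\big)\,(y-q)\cdot\partial_y.$$
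Call the resulting map $\Sigma$. By (S2), the total length is at most $C\sum_j(2^{-j}r)^{1-s}\le C'r^{1-s}$, independently of $J$.

The map $\Sigma$ preserves $x$, and for $|x|\le2$ its action on $y$ is independent of $x$. For large $J$, that action sends each $r$-ball of the family into the concentric $\delta$-ball. Hence $\Sigma^{-1}T\Sigma$ preserves $y$ and does not decrease $x$. Over the balls of the family, it maps $\{x>-1\}$ into $\{x>1\}$.

The composition of these maps over all families displaces $U_0$, with total length $O(r^{1-s})$. ∎

Now let $m=n+1$. The space $S^*\mathbb R^m$ of co-oriented contact elements has dimension $2n+1$, and its fibres are Legendrian spheres. The ball $\Omega$ also contains a Legendrian sphere. By the Legendrian neighbourhood theorem, for some small ball $B\subset\mathbb R^m$, a neighbourhood of $S^*\mathbb R^m|_{\overline B}$ has a contact embedding into $\Omega$.

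A vector field $u$ supported in $B$ lifts to a contact field with Hamiltonian $b(x,\xi)\langle\xi,u(x)\rangle$, where $b$ is a fixed smooth function. This Hamiltonian is compactly supported in $\Omega$. By (S1) and (S3), its norm is at most $C\|u\|_{s,p}$.

The lifts of the flows in Lemma 10 thus displace $U=S^*U_0$ with arbitrarily small length. Apply Lemma 8 with $F_j=F$. ∎

## 5. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Every $\varphi\ne\mathrm{id}$ displaces a nonempty open set, so Corollary 6 gives non-degeneracy. In the complementary range, Proposition 7 shows that the normal subgroup $\{\ell=0\}$ is nontrivial. By simplicity it is all of $\mathcal G$. ∎

*Proof of Theorem 2.* For $\sigma\ge0$, positivity follows from (6).

For potentials supported in a fixed coordinate ball, $\|X\|_{H^\sigma}\le C\|H\|_{H^s}$ with $s=\max(\sigma+1,0)$. Proposition 7 is local, so it applies with $p=2$. It gives degeneracy for $\sigma\le-1/2$ in dimension two. In higher dimensions $m\ge2$, so it gives degeneracy for all $\sigma<0$.

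It remains to treat surfaces with $-1/2<\sigma<0$. Given $\varphi\ne\mathrm{id}$, choose concentric Darboux discs $\Omega\Subset\Omega'\Subset\Omega''$ such that $\varphi$ displaces $\Omega$. Every area-preserving field $X$ has a Hamiltonian $H$ on $\Omega''$. Normalize it to have mean zero on $\Omega$. We claim that
$$\|H\|_{H^{\sigma+1}(\Omega)}\le C\|X\|_{H^\sigma(M)}.\tag{9}$$

Choose $\chi'\in C_c^\infty(\Omega'')$ equal to $1$ on $\Omega'$, and let $u$ be the Newtonian potential of $\operatorname{div}(\chi'\nabla H)$. Elliptic regularity gives $\|u\|_{H^{\sigma+1}(\Omega')}\le C\|X\|_{H^\sigma}$. The function $H-u$ is harmonic on $\Omega'$, and its gradient has $H^\sigma(\Omega')$ norm at most $C\|X\|_{H^\sigma}$. Interior estimates bound this gradient uniformly on $\Omega$. Together with the normalization, this proves (9).

Apply Proposition 5 with $n=1$, $p=2$ and $s=\sigma+1>1/2$. By (9), the lengths of all area-preserving isotopies from the identity to $\varphi$ have a common positive lower bound. ∎

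## 6. Uniqueness of generators

In [BS], null Hamiltonians are added by composing the approximating flows. That does not work here, since the constants $C_\psi$ can be unbounded along a uniformly convergent sequence. We obtain the linear structure from the Trotter formula instead.

### 6.1 Proof of Theorem 3(1)

Define $\ell$ and $C_\psi$ using the norm $\|\cdot\|$ of $E$. Recall that $\mathrm{Homeo}(M)$ is a topological group under uniform convergence. For $\varphi$ in the closure of $\mathcal G$ in this group, put
$$\rho(\varphi)=\inf\{\liminf_j\ell(\varphi_j):\ \varphi_j\in\mathcal G,\ \varphi_j\to\varphi\text{ uniformly}\}\in[0,\infty].$$
The function $\rho$ is lower semicontinuous, subadditive and invariant under inversion. It satisfies $\rho\le\ell$ on $\mathcal G$, and $\rho(\psi^{-1}\varphi\psi)\le C_\psi\rho(\varphi)$ for $\psi\in\mathcal G$.

If $\varphi\ne\mathrm{id}$, all maps close to $\varphi$ displace a common ball. By Corollary 6, $\rho(\varphi)>0$.

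For smooth autonomous $K$ define
$$N(K)=\sup_{t>0}\rho(\varphi_K^t)/t\le\|K\|.$$
This function is absolutely homogeneous. The Trotter formula
$$\varphi^t_{K+K'}=\lim_{j\to\infty}\big(\varphi_K^{t/j}\varphi_{K'}^{t/j}\big)^j\quad\text{(uniformly on $M$)}\tag{10}$$
and lower semicontinuity show that it is subadditive. So $N$ extends to a continuous seminorm on $E$. It satisfies $N(\psi^*h)\le C_\psi N(h)$, and it is positive on nonzero smooth elements of $E$.

**Lemma 11.** *$N$ is a norm on $E$.*

*Proof.* This is the averaging argument of [BS]. The kernel $Z$ of $N$ is a closed linear subspace invariant under $\mathcal G$.

Choose smooth $K_1,\dots,K_l$ whose vector fields span every tangent space. For $v\in\mathbb R^l$ put $\psi_v=\varphi_{K_1}^{v_1}\cdots\varphi_{K_l}^{v_l}$. Let $\beta_\epsilon$ be a compactly supported smooth approximate identity on $\mathbb R^l$.

Let $h\in Z$. The map $v\mapsto\psi_v^*h\in E$ is continuous, by density of smooth functions and local boundedness of $C_{\psi_v}$. Hence
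$$h_\epsilon=\int\beta_\epsilon(v)\,\psi_v^*h\,dv$$
belongs to $Z$ and converges to $h$.

For small $v$, the map $(v,x)\mapsto(\psi_v(x),x)$ is a submersion. Integration along its fibres shows that $h\mapsto h_\epsilon$ has a smooth kernel for small $\epsilon$. Thus $h_\epsilon$ is a smooth element of $Z$, so it is zero. It follows that $h=0$. ∎

Suppose that $H$ and $H'$ both generate $\Phi$. Let $t<1$ be a common Lebesgue point of these $E$-valued functions. Put
$$h=H_t,\qquad h'=H'_t,\qquad\Psi_\tau=\Phi_{t+\tau}\Phi_t^{-1}.$$
Let $C_0$ bound $C_\psi$ on a $C^\infty$ neighbourhood of the identity.

Fix smooth $K$ and $K'$. Apply (2) to the approximating flows on $[t,t+\tau]$ and pass to the limit. For small $\tau$ this gives
$$\rho(\varphi_K^{-\tau}\Psi_\tau)\le C_0\int_t^{t+\tau}\|H_u-K\|\,du\le C_0\tau\|h-K\|+o(\tau).$$
The same estimate holds with $K'$ and $h'$. Since $\varphi_K^{-\tau}\varphi_{K'}^\tau=(\varphi_K^{-\tau}\Psi_\tau)(\varphi_{K'}^{-\tau}\Psi_\tau)^{-1}$, we obtain
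$$\rho(\varphi_K^{-\tau}\varphi_{K'}^\tau)\le C_0\tau\big(\|h-K\|+\|h'-K'\|\big)+o(\tau).$$
By (10) and lower semicontinuity,
$$N(K'-K)\le C_0\big(\|h-K\|+\|h'-K'\|\big).$$
Let $K\to h$ and $K'\to h'$ in $E$. Then $N(h'-h)=0$, so $h=h'$ by Lemma 11. Almost every $t$ is a common Lebesgue point, so $H=H'$. ∎

### 6.2 Proof of Theorem 3(2)

Let $K$ be smooth and let $\epsilon>0$. Write $K=\sum_{i=1}^lK_i$, with each $K_i$ compactly supported in a Darboux ball $\Omega_i$ of diameter less than $\epsilon$. In case Ham, first normalize $K$ to have mean zero, and arrange that each $K_i$ has mean zero. This is possible because $M$ is connected.

By Proposition 7 and the local simplicity results in §2, $\ell_{\Omega_i}(\varphi_{K_i}^{t})=0$ for every $t$.

Divide $[0,1]$ into intervals of equal length $\tau$. On each interval, first follow the flow of $K/(1-\tau)$ for time $\tau-\tau^2$. This produces $\varphi_K^\tau$. In the remaining time $\tau^2$, follow in succession paths supported in $\Omega_i$ that end at $\varphi_{K_i}^{-\tau}$, chosen with total length at most $\tau^2$. The resulting Hamiltonian $H$ satisfies
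$$\int_0^1\|H_t-K\|\,dt\le(2\|K\|+1)\tau.$$

Each full interval contributes the map $\varphi_{K_l}^{-\tau}\cdots\varphi_{K_1}^{-\tau}\varphi_K^\tau$, which moves points by $O(\tau^2)$. All completed intervals together therefore move points by $O(\tau)$. Within the current interval, the flow of $K$ and the completed correcting paths move points by $O(\tau)$. The one unfinished correcting path moves them by less than $\epsilon$.

So the whole isotopy stays within $\epsilon+O(\tau)$ of the identity. Let $\epsilon\to0$, choosing $\tau$ sufficiently small for each $\epsilon$. This shows that $K$ generates the constant path. ∎
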